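# A blow-up result for the compressible Euler equations with positive excess energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smooth, compactly supported disturbance of a uniform polytropic gas in dimension $n=2,3$ blows up in finite time whenever its conserved quantities satisfy a single inequality. If the entropy is nowhere below its background value and $\gamma\le 1+2/n$, the inequality says that the excess energy is positive, and this threshold is sharp. Nothing is assumed on the size, the vorticity or the symmetry of the data. In particular, every nonzero compactly supported velocity field imposed on a uniform gas produces a singularity. The proof combines the Radon transform with a comparison argument along a slightly supersonic plane. As a further application, we show that any system of conservation laws with a convex entropy and a simple, genuinely nonlinear fastest mode has arbitrarily small smooth data with no global Lipschitz solution.

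**Keywords** compressible Euler equations, blow-up, lifespan, Radon transform, genuine nonlinearity, magnetohydrodynamics

**AMS Classification (2020)** 35B44, 35L65, 35Q31, 44A12, 76N10

## 1. Introduction

We study the Cauchy problem for a polytropic gas,
$$
\begin{cases}
\partial_t\rho+\operatorname{div}(\rho u)=0,\\
\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p=0,\qquad p=\gamma^{-1}\rho^\gamma e^{S},\\
\partial_tS+u\cdot\nabla S=0,\\
(\rho,u,S)(0,x)=(\rho_0,u_0,S_0)(x),
\end{cases}\tag{1.1}
$$
where $x\in\mathbb R^n$, $n\in\{2,3\}$ and $\gamma>1$. The data are smooth, $\rho_0>0$, and $(\rho_0,u_0,S_0)=(1,0,0)$ outside a ball $B_R$. The background pressure is $\bar p=1/\gamma$ and the background sound speed is $1$. Any uniform state is reduced to this one by a Galilean transformation and a choice of units.

For certain nonlinear wave equations in three dimensions, John [12] proved that all nontrivial compactly supported solutions blow up (see also [4]). This fails for (1.1), which has stationary vortices and stationary hot spots. It is therefore natural to ask which values of the conserved quantities force a singularity. The known blow-up results come from three kinds of arguments:

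- *Integral inequalities.* Sideris [22] proved blow-up in two situations for $n=3$. In the first, the excess mass and a related entropy integral are nonnegative and the outgoing radial momentum is large. In the second, two weighted integrals of the data have a sign near the edge of the support. See Rammaha [20] for $n=2$. Jin and Zhou [10] and Lai and Schiavone [15] used exponential test functions instead, and assumed that the corresponding linear functional of the data is positive.
- *Geometric analysis of small solutions* with a nontrivial acoustic part [1, 2, 6, 7].
- *Construction of particular singularities*, such as shocks with vorticity [5, 17] and implosions [18].

To our knowledge, these results do not decide the simplest case, that of a uniform gas set in motion by an arbitrary velocity field $u_0$. If $\operatorname{div}u_0=0$, no sound is radiated at the linear level and all the linear functionals mentioned above vanish. Moreover, for $n=2$ the incompressible flow with datum $u_0$ is global.

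A second question is whether small solutions break down for general systems of conservation laws. In one dimension this is the theory of Lax [16] and John [11]. In several dimensions we know of results for large data [21], for planar or nearly planar waves [3, 25], and for special cases of elastodynamics and magnetohydrodynamics [10].

In this paper we answer the first question with a sharp constant, and we give a partial answer to the second for general systems. We follow the scheme used by Lai, Palmieri and Takamura [14] for the critical Euler–Poisson–Darboux–Tricomi equation, which goes back to Yordanov and Zhang [26]. The Radon transform reduces the problem to one dimension, the source in the reduced problem has a sign, and the geometry near the front produces a logarithmic divergence in the critical case. For quadratic conservation laws the critical case is $n=3$.

The sign of the source for (1.1) is a form of Sideris' convexity argument, and our comparison lemma is a form of the Hopf–Lax inequality. Entropy was used to absorb unsigned terms in a Sideris functional, for large one-dimensional data, in [9].

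**Notations.** We write $u_\omega=u\cdot\omega$ for a unit vector $\omega$, and we set
$$\mathcal T_2(z)=z^2,\qquad \mathcal T_3(z)=e^z,\qquad G(z)=\frac{z^\gamma-1}{\gamma}-(z-1)\ge0 .$$
The letter $C$ denotes positive constants that may change from line to line.

### 1.1 Main results

**Definition 1.1.** A *classical solution* of (1.1) on $[0,T)$ is a solution of class $\mathcal C^1([0,T)\times\mathbb R^n)$ with $\rho>0$. It is well known to exist for short times and to be unique [8]. Its maximal existence time is the *lifespan* $T_*$.

Let us introduce
$$\vartheta=\max\{0,\,1-e^{S/(2\gamma)}\},\qquad \sigma=\rho(1-\vartheta)^2,\qquad \Pi=p-\bar p-(\sigma-1).$$
Since $p\ge\sigma^\gamma/\gamma$, we have $\Pi\ge G(\sigma)\ge0$. The following integrals over $\mathbb R^n$ are conserved:
$$\mathcal E=\int\Big(\frac{\rho|u|^2}{2}+\frac{p-\bar p}{\gamma-1}\Big)dx,\qquad M=\int(\sigma-1)\,dx,\qquad \Lambda=\int\rho\vartheta^2dx,$$
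$$E=\int\Big(\frac{\rho|u|^2}{2}+\frac{\Pi}{\gamma-1}\Big)dx=\mathcal E-\frac{M}{\gamma-1}.$$
We call $\mathcal E$ the *excess energy*. If $S_0\ge0$, and in particular for isentropic flows, then $\vartheta=0$, $\Lambda=0$, and $M$ is the excess mass. In that case $E>0$ unless the data are $(1,0,0)$ everywhere.

**Theorem 1.2.** *Let $n\in\{2,3\}$, $\gamma>1$ and $\kappa=\min\{2/n,\gamma-1\}$.*

*(i) If $\kappa E+M>2\Lambda$, then $T_*<\infty$.*

*(ii) If $\int_{x\cdot\omega>s}\big(\rho_0u_0\cdot\omega+\rho_0(1-2\vartheta_0)-1\big)dx>0$ for some half-space, then $T_*<\infty$.*

*(iii) If $S_0\ge0$, $M\ge0$ and the data are not constant, then*
$$T_*\le 12R\;\mathcal T_n\Big(C\Big(1+\frac{R^n}{M+E}\Big)\Big),\qquad C=C(n,\gamma).$$

For $\gamma\le1+2/n$ we have $\kappa E+M=(\gamma-1)\mathcal E$. This gives the first statement below, and the second follows from (iii).

**Corollary 1.3.** *If $\gamma\le1+2/n$ and $S_0\ge0$, every disturbance with positive excess energy blows up in finite time.*

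*For any $\gamma>1$ and any nonzero $v\in\mathcal C_0^\infty(\mathbb R^n;\mathbb R^n)$, the solution with data $(1,\varepsilon v,0)$ blows up in finite time for every $\varepsilon>0$. For $\varepsilon\le1$ we have $T_*\le C\varepsilon^{-4}$ if $n=2$, and $T_*\le\exp(C\varepsilon^{-2})$ if $n=3$.*

The constant $\kappa$ is optimal for all $n$ and $\gamma$ considered.

**Proposition 1.4.** *For every $\kappa'>\kappa$ there are data with $S_0\ge0$, $\kappa'E+M>0$ and $T_*=\infty$. If $\gamma\le1+2/n$, there are nonconstant data with $S_0\ge0$, $\mathcal E=0$ and $T_*=\infty$.*

**Remark 1.** When $S_0\ge0$, part (i) removes the largeness assumption from the first theorem of [22]. For isentropic flows, the case $M>0$ can also be reached by rescaling the test function of [10]. The main new range is $-\kappa E<M\le0$.

Part (ii) contains the second theorem of [22]. Indeed, for $n=3$ and $s>0$, the averages of $(x\cdot\omega-s)_+$ and $\mathbf 1_{\{x\cdot\omega>s\}}\omega$ over the unit sphere are
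$$\frac{(|x|-s)_+^2}{4|x|}\qquad\text{and}\qquad\frac{(|x|^2-s^2)_+}{4|x|^3}\,x,$$
which are Sideris' weights.

We turn to general systems. Let $V$ take values in $\mathbb R^m$ and satisfy
$$\partial_tV+\sum_j\partial_jF_j(V)=0,\qquad \partial_t\eta(V)+\sum_j\partial_jq_j(V)=0,\tag{1.2}$$
where $F_j,\eta,q_j$ are smooth. We assume that, with symmetric matrices $A_j$,
$$F_j=A_jV+O(|V|^2),\qquad \eta=\tfrac12|V|^2+O(|V|^3),\qquad q_j=\tfrac12A_jV\cdot V+O(|V|^3).\tag{1.3}$$
Every system with an entropy whose Hessian is positive definite takes this form near a constant state, after passing to the relative entropy and changing variables linearly [8]. A classical solution is a $\mathcal C^1$ function satisfying both laws in (1.2).

Let $\lambda(\xi)$ be the largest eigenvalue of $A(\xi)=\sum\xi_jA_j$, and let $F_\omega=\sum\omega_jF_j$. We need Lax's condition of genuine nonlinearity in one direction only.

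**(GN)** For some unit vector $\omega$, the eigenvalue $c=\lambda(\omega)$ is simple and has a unit eigenvector $r$ with $\beta:=r\cdot D^2F_\omega(0)(r,r)>0$.

Replacing $r$ by $-r$ changes the sign of $\beta$, so the condition only asks that $\beta\neq0$.

**Theorem 1.5.** *Let $n\in\{2,3\}$ and assume (1.3) and (GN). There is $\delta>0$, depending only on the system and on $\omega$, with the following properties.*

*(a) Let $V(0)=\varepsilon f$, where $f\in\mathcal C_0^\infty$ and $\int_{x\cdot\omega>s}r\cdot f\,dx>0$ for some $s$. For small $\varepsilon>0$, a classical solution on $[0,T)$ with $|V|\le\delta$ has $T\le\mathcal T_n(C/\varepsilon)$. If a classical solution exists beyond that time, then $\|\nabla V(t)\|_{L^\infty}\ge C^{-1}\varepsilon^{-2/n}$ for some $t\le\mathcal T_n(C/\varepsilon)$. Here $C$ is independent of $\varepsilon$.*

*(b) Let $V(0)=V_0\in\mathcal C_0^\infty$ be nonzero, of any size, and let $h=\max\{x\cdot\omega:x\in\operatorname{supp}V_0\}$. Suppose that $r\cdot V_0\ge\beta_0|V_0|$ on $\{x\cdot\omega>s_1\}$ for some $\beta_0>0$ and $s_1<h$. Then there is no global classical solution with bounded gradient.*

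**Remark 2.** Theorem 1.5 is weaker than finite-time blow-up. It does not exclude a solution that stays smooth while its amplitude and gradient become large. We show in Section 6.2 that it applies to three-dimensional ideal magnetohydrodynamics with an arbitrary uniform background field.

Section 2 describes the support of a solution. Section 3 carries out the reduction to one dimension, and Section 4 proves the comparison lemma. Theorem 1.2 and Proposition 1.4 are proved in Section 5, and Theorem 1.5 in Section 6.

## 2. Preliminary results

In Sections 2–4, $V$ is a classical solution of (1.2)–(1.3) on $[0,T)$ with $\operatorname{supp}V(0)\subset \overline{B_R}$. We fix a unit vector $\omega$ for which $c=\lambda(\omega)$ is simple. No smallness of $V$ is assumed.

This setting includes (1.1). In the variables mass, momentum and total energy, $-\rho S$ is an entropy with positive definite Hessian, and $\lambda(\xi)=|\xi|$ is simple for $\xi\ne0$.

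### 2.1 Propagation of the support

The following fact is standard (cf. [21, 22]).

**Lemma 2.1.** *Let $h(\xi)=\max\{x\cdot\xi:x\in\operatorname{supp}V(0)\}$. If $x\in\operatorname{supp}V(t)$, then $x\cdot\xi\le h(\xi)+t\lambda(\xi)$ for every $\xi$.*

*Proof.* Let $|\xi|=1$ and $\lambda'>\lambda(\xi)$. By (1.3), for small $|V|$ we have
$$\eta\ge\tfrac14|V|^2,\qquad q\cdot\xi-\lambda'\eta\le0.\tag{2.1}$$

First let $D_t$ be a ball whose radius shrinks with a speed $L>\max_{|\xi|=1}|\lambda(\xi)|$, and suppose that $V(0)=0$ on $D_0$. Assume that $V(t)=0$ on $D_t$ for $t\le t_1$. By uniform continuity, $|V|$ is small on $D_t$ for $t$ slightly larger than $t_1$. Then (1.2) and (2.1) show that $\int_{D_t}\eta\,dx$ does not increase, so $V(t)$ still vanishes on $D_t$. By continuation it vanishes on $D_t$ for all $t$, and hence $\operatorname{supp}V(t)\subset \overline{B_{R+Lt}}$.

Since the support is now known to be compact, the same argument applies to $D_t=\{x\cdot\xi\ge h(\xi)+\lambda't\}$. It remains to let $\lambda'\downarrow\lambda(\xi)$. ∎

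### 2.2 Plane sections near the front

**Lemma 2.2.** *Let $s_0<R$ and $d=R-s_0$. For $s\ge s_0$, the section of $\operatorname{supp}V(t)$ by the plane $x\cdot\omega=s+ct$ has $(n-1)$-dimensional measure at most*
$$\mu(t)=C_1\big[d\,(d+R+t)\big]^{\frac{n-1}2},$$
*where $C_1$ depends only on $\lambda$ and $\omega$.*

*Proof.* Since $c$ is simple, $\lambda$ is smooth near $\omega$. Put $z=\nabla\lambda(\omega)$. There is $\zeta_0>0$ such that
$$\lambda(\omega+\zeta)\le c+z\cdot\zeta+C|\zeta|^2\qquad\text{for }\zeta\perp\omega,\ |\zeta|\le\zeta_0.$$
Let $x$ belong to the section. We apply Lemma 2.1 with $\xi=\omega+\zeta$ and use $h(\xi)\le R(1+|\zeta|^2)$. This gives
$$(x-tz)\cdot\zeta\le d+C(R+t)|\zeta|^2 .$$
Now take $|\zeta|=\zeta_0\sqrt{d/(d+R+t)}$, with arbitrary direction in $\omega^\perp$. The right-hand side is at most $Cd$. Hence the projection of $x-tz$ on $\omega^\perp$ has length at most $C\sqrt{d(d+R+t)}$. ∎

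## 3. One-dimensional representation via the Radon transform

Let $\Psi$ and $\mathbf F$ be continuous functions that vanish outside the support of $V$ and satisfy
$$\partial_t\Psi+\operatorname{div}\mathbf F=0$$
in the sense of distributions. Their flux through a plane moving with speed $c$ is
$$N=\mathbf F\cdot\omega-c\Psi .$$
The Radon transform $\mathcal R[g](t,y)=\int_{x\cdot\omega=y}g(t,x)\,d\sigma_x$ turns the conservation law into the one-dimensional equation
$$(\partial_t+c\,\partial_y)\mathcal R[\Psi]=-\partial_y\mathcal R[N].$$
We integrate this equation in $y$ and set
$$\Phi(t,s)=\int_{s+ct}^\infty\mathcal R[\Psi](t,y)\,dy=\int_{x\cdot\omega>s+ct}\Psi(t,x)\,dx .$$
Then
$$\partial_t\Phi(t,s)=\mathcal R[N](t,s+ct),\qquad \partial_s\Phi(t,s)=-\mathcal R[\Psi](t,s+ct).\tag{3.1}$$
Both right-hand sides are continuous, so $\Phi\in\mathcal C^1$. In particular, we have the representation
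$$\Phi(t,s)=\Phi(0,s)+\int_0^t\mathcal R[N](t',s+ct')\,dt'.\tag{3.2}$$
By Lemma 2.1,
$$\Phi(t,s)=0\qquad\text{for }s\ge R.\tag{3.3}$$

## 4. Comparison argument along a supersonic plane

The next lemma takes the place of the Kato-type lemma of [14]. We follow $\Phi$ along a plane that moves slightly faster than sound. This plane eventually overtakes the front, while $\Phi$ decreases along it by as little as we wish.

**Lemma 4.1.** *Let $n\in\{2,3\}$, $0\le t_0<T$ and $\Phi(t_0,s_0)\ge\Theta>0$. Assume that there are $a_0,C_0>0$ such that*
$$N-a\Psi\ge-C_0a^2\qquad\text{for all }a\in[0,a_0]\tag{4.1}$$
*in the region $\{t_0\le t<T,\ x\cdot\omega\ge s_0+ct\}$. Then $d=R-s_0$ is positive and*
$$T\le(t_0+R+d)\,\mathcal T_n\Big(C\Big(1+\frac{d^{\,n}}{\Theta}\Big)\Big),\tag{4.2}$$
*where $C\ge1$ depends only on $a_0,C_0,C_1$.*

*Proof.* We have $d>0$ by (3.3). Define
$$b=\min\Big\{a_0C_1d^{\,n-1},\ \frac{\Theta}{2C_0d}\Big\},\qquad s(t)=s_0+b\int_{t_0}^t\frac{dt'}{\mu(t')}.$$
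Then $a(t):=s'(t)=b/\mu(t)$ lies in $[0,a_0]$. The function $N-a\Psi$ vanishes outside the support of $V$. Therefore (3.1), (4.1) and Lemma 2.2 give
$$\frac{d}{dt}\Phi(t,s(t))=\mathcal R[N-a(t)\Psi](t,s(t)+ct)\ge-C_0\,a(t)^2\mu(t)=-C_0\,b\,s'(t).$$
If $s(t_1)=R$ for some $t_1<T$, then $\Phi(t_1,R)\ge\Theta-C_0bd\ge\Theta/2$, which contradicts (3.3).

Thus $s(t)<R$ on $[t_0,T)$, and so $\int_{t_0}^T\mu^{-1}dt\le d/b$. By the definitions of $\mu$ and $b$,
$$\int_{t_0}^T\frac{dt}{(d+R+t)^{(n-1)/2}}\le C\,d^{\frac{3-n}2}\Big(1+\frac{d^{\,n}}\Theta\Big).$$
The integral grows like a square root of $T$ for $n=2$ and like a logarithm for $n=3$. Evaluating it yields (4.2). ∎

## 5. Blow-up for the Euler equations

Here $c=1$ for every direction $\omega$.

### 5.1 The sign of the source

The entropy $S$ is constant along particle paths. Consequently,
$$\partial_t(\rho g(S))+\operatorname{div}(\rho g(S)u)=0$$
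in the sense of distributions for every continuous $g$, and $1-\vartheta\ge\tau_0:=1-\max\vartheta_0>0$. We apply Section 3 to
$$\Psi_\omega=\rho u_\omega+\rho(1-2\vartheta)-1,\qquad \mathbf F_\omega=\rho u_\omega u+(p-\bar p)\omega+\rho(1-2\vartheta)u,$$
and we denote the corresponding functions by $N_\omega$ and $\Phi_\omega$. With $w=u_\omega-\vartheta$, a direct computation gives
$$N_\omega=\rho w^2+\Pi\ge0,\qquad \Psi_\omega=\rho w+(\sigma-1)+\rho\vartheta(1-\vartheta).\tag{5.1}$$

The last term of $\Psi_\omega$ is not controlled by $N_\omega$, so we perturb the pair. For $0<\tau\le\tau_0$, let $\Psi^\tau=\Psi_\omega-\tau\rho\vartheta$ and $\mathbf F^\tau=\mathbf F_\omega-\tau\rho\vartheta u$. Then
$$N^\tau=\rho w^2+\Pi-\tau\rho\vartheta w+\tau\rho\vartheta(1-\vartheta).$$

**Lemma 5.1.** *The pair $(\Psi^\tau,N^\tau)$ satisfies (4.1) everywhere, with $a_0=\tau/2$ and $C_0=C_0(\gamma,\tau_0)$.*

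*Proof.* Let $0\le a\le\tau/2$. Using $\Psi^\tau\le\Psi_\omega$, (5.1) and $\Pi\ge G(\sigma)$, we get
$$
\begin{aligned}
N^\tau-a\Psi^\tau&\ge\rho\big[w^2-(a+\tau\vartheta)w\big]+(\tau-a)\rho\vartheta(1-\vartheta)+G(\sigma)-a(\sigma-1)\\
&\ge-\tfrac12\rho a^2-\tfrac12\rho\tau^2\vartheta^2+\tfrac12\tau\tau_0\rho\vartheta+G(\sigma)-a(\sigma-1).
\end{aligned}
$$
The second and third terms have a nonnegative sum, because $\tau\vartheta\le\tau_0$. Moreover $\rho\le\sigma/\tau_0^2$. Hence
$$N^\tau-a\Psi^\tau\ge G(\sigma)-y(\sigma-1)-\frac{a^2}{2\tau_0^2},\qquad y:=a+\frac{a^2}{2\tau_0^2}.$$
Here $y\le1$ and $y\le Ca$. The convex function $z\mapsto G(z)-y(z-1)$ has its minimum at $z=(1+y)^{1/(\gamma-1)}\le1+Cy$. Since $G\ge0$, this minimum is at least $-Cy^2$, and the claim follows. ∎

**Lemma 5.2.** *If $T_*=\infty$, then $\Phi_\omega(t,s)\le0$ for all $t\ge0$, $s\in\mathbb R$ and $|\omega|=1$.*

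*Proof.* Suppose that $\Phi_\omega(t_0,s_0)>0$. For small $\tau$, the integral of $\Psi^\tau(t_0,\cdot)$ over the same half-space is also positive. Lemmas 5.1 and 4.1 then give $T_*<\infty$. ∎

### 5.2 Proof of Theorem 1.2

Part (ii) is Lemma 5.2 at $t=0$.

*Proof of (i).* Assume that $T_*=\infty$. By (3.2) and Lemma 5.2,
$$\int_0^\infty\mathcal R[N_\omega](t,s+t)\,dt\le-\Phi_\omega(0,s)\qquad\text{for all }s\in\mathbb R.$$
We multiply by $ke^{ks}$, where $k>0$, and integrate in $s$. Since $N_\omega\ge0$, we may exchange the integrals and obtain
$$k\int_0^\infty e^{-kt}\int e^{kx\cdot\omega}N_\omega(t,x)\,dx\,dt\le-\int e^{kx\cdot\omega}\Psi_\omega(0,x)\,dx.\tag{5.2}$$

We have no information on where the energy is located at later times. The dependence on its location disappears when we pair opposite directions. Indeed, by (5.1) and the inequality between arithmetic and geometric means,
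$$\tfrac12\big(e^{kx\cdot\omega}N_\omega+e^{-kx\cdot\omega}N_{-\omega}\big)\ge\rho\,|u_\omega-\vartheta|\,|u_\omega+\vartheta|+\Pi\ge\rho u_\omega^2+\Pi-\rho\vartheta^2 .$$
Furthermore, by the definition of $\kappa$,
$$\int\Big(\frac{\rho|u|^2}{n}+\Pi\Big)dx\ge\kappa E\qquad\text{for every }t.\tag{5.3}$$

Now we average (5.2) over the $2n$ directions $\pm e_1,\dots,\pm e_n$. The left-hand side is at least
$$k\int_0^\infty e^{-kt}(\kappa E-\Lambda)\,dt=\kappa E-\Lambda .$$
As $k\to0$, the momentum terms on the right-hand side cancel in pairs, and that side tends to
$$-\int\big(\rho_0(1-2\vartheta_0)-1\big)dx=\Lambda-M .$$
Thus $\kappa E+M\le2\Lambda$, which proves (i).

*Proof of (iii).* Now $\vartheta=0$, so $N_\omega=N_{-\omega}=\rho u_\omega^2+\Pi$. Lemma 5.1 with $\tau=\tau_0=1$ applies to $\Psi_\omega$ itself, with constants depending only on $\gamma$. We may assume that $T_*>3R$.

For $s\le-R$ we have $\Phi_\omega(0,s)=M+\omega\cdot\int\rho_0u_0\,dx$. Let $\Theta$ be the average of $\Phi_\omega(3R,s)$ over $s\in[-7R,-R]$ and over the $2n$ directions above. By (3.2),
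$$\Theta=M+\frac1{12nR}\sum_{\omega=\pm e_j}\int_0^{3R}\int_{\{-7R\le x\cdot\omega-t\le-R\}}N_\omega\,dx\,dt .$$
For $R\le t\le3R$, the support lies in $|x|\le4R$. Given such a point $x$ and an index $j$, choose the sign of $\omega=\pm e_j$ so that $x\cdot\omega\le0$. Then $-7R\le x\cdot\omega-t\le-R$. Therefore (5.3) gives
$$\Theta\ge M+\frac{2R}{12R}\,\kappa E=M+\frac{\kappa E}{6}.$$
Hence $\Phi_\omega(3R,s_0)\ge M+\kappa E/6$ for some $\omega$ and some $s_0\in[-7R,-R]$. Lemma 4.1, with $t_0=3R$ and $d\le8R$, completes the proof. ∎

### 5.3 Proof of Proposition 1.4

*Hot spots.* Let $S_0\in\mathcal C_0^\infty$ be nonnegative and nonzero, and put $u=0$, $\rho=e^{-S_0/\gamma}$. Then $p=\bar p$, so this is a stationary solution. It has $\mathcal E=0$ and $-M/E=\gamma-1$. This proves the proposition when $\gamma\le1+2/n$.

*Vortices.* There exist $v,P\in\mathcal C_0^\infty(\mathbb R^n)$, with $v\ne0$, such that
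$$\operatorname{div}v=0,\qquad v\cdot\nabla v+\nabla P=0,\qquad v\cdot\nabla P=0 .$$
For $n=2$, take $v=g(|x|)x^\perp$ and $P=-\int_{|x|}^\infty g(y)^2y\,dy$ with $g\in\mathcal C_0^\infty((0,\infty))$. For $n=3$, this is Gavrilov's theorem [13].

Following the substitution principle of Munk and Prim [19], for small $\varepsilon$ we set
$$S=0,\qquad p=\bar p+\varepsilon^2P,\qquad\rho=(\gamma p)^{1/\gamma},\qquad u=\varepsilon\rho^{-1/2}v .$$
Then $\operatorname{div}(\rho u)=0$ and $\rho u\otimes u=\varepsilon^2v\otimes v$, so this is a stationary solution of (1.1).

Testing the equation for $v$ with $x$ gives $\int(|v|^2+nP)\,dx=0$. Consequently,
$$-M=\frac{\varepsilon^2}{n}\|v\|_{L^2}^2+\int\Pi\,dx,\qquad E=\frac{\varepsilon^2}{2}\|v\|_{L^2}^2+\int\frac{\Pi}{\gamma-1}\,dx .$$
Since $\int\Pi\,dx=O(\varepsilon^4)$, we find that $-M/E\to2/n$ as $\varepsilon\to0$. This settles the case $\gamma>1+2/n$. ∎

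## 6. General systems

### 6.1 Proof of Theorem 1.5

The flux of $r\cdot V$ need not have a sign. We correct it with the entropy, whose flux through a plane moving with the fastest speed controls all the other modes. For a constant $K>0$, let
$$\Psi=r\cdot V-K\eta(V),\qquad N=r\cdot\big(F_\omega(V)-cV\big)+K\big(c\,\eta(V)-q(V)\cdot\omega\big).$$
Since $r\cdot(A(\omega)-c)V=0$, assumption (1.3) gives
$$N=\tfrac12\,r\cdot D^2F_\omega(0)(V,V)+\tfrac K2\,(c-A(\omega))V\cdot V+O(|V|^3).$$

Write $V=yr+V'$ with $V'\perp r$. The first term is at least $\frac\beta4y^2-C|V'|^2$. The second is at least $\frac K2\nu|V'|^2$, where $\nu>0$ is the gap between $c$ and the rest of the spectrum of $A(\omega)$. We fix $K$ so that the sum of the two terms is at least $\frac\beta4|V|^2$. We then fix $\delta$ so that, for $|V|\le\delta$,
$$N\ge\tfrac\beta8|V|^2,\qquad \tfrac14|V|^2\le\eta\le|V|^2 .$$
For such $V$ we have $\Psi\le|V|$, and hence
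$$N-a\Psi\ge-2a^2/\beta\qquad\text{for all }a\ge0.\tag{6.1}$$

*Proof of (a).* For small $\varepsilon$ we have $\Phi(0,s)\ge\varepsilon/C$. If $|V|\le\delta$ on $[0,T)$, then (6.1) and Lemma 4.1 give $T\le\mathcal T_n(C/\varepsilon)$.

Suppose that a classical solution exists beyond this time. Then there is a first time $t_1\le\mathcal T_n(C/\varepsilon)$ at which $\|V(t_1)\|_{L^\infty}=\delta$. Conservation of $\int\eta\,dx$ gives $\|V(t_1)\|_{L^2}^2\le C\varepsilon^2$. With $L=\|\nabla V(t_1)\|_{L^\infty}$, we have $|V(t_1)|\ge\delta/2$ on a ball of radius $\delta/(2L)$. Therefore $\delta^{n+2}L^{-n}\le C\varepsilon^2$, which is the stated bound.

*Proof of (b).* Suppose that $V$ is global and $|\nabla V|\le L$. By Lemma 2.1, $V$ vanishes for $x\cdot\omega\ge h+ct$. Hence
$$|V|\le L(h-s_0)\qquad\text{on }\{x\cdot\omega\ge s_0+ct\}.$$
Choose $s_0\in(s_1,h)$ with $L(h-s_0)\le\min\{\delta,\beta_0/(2K)\}$. Then (6.1) holds in this region, and $\Psi(0,x)\ge\frac{\beta_0}2|V_0(x)|$ for $x\cdot\omega\ge s_0$. By the definition of $h$, the function $V_0$ does not vanish identically there. Thus $\Phi(0,s_0)>0$, and Lemma 4.1 gives a contradiction. ∎

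### 6.2 Ideal magnetohydrodynamics

Consider in $\mathbb R^3$ the system
$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_tB=\operatorname{curl}(u\times B),\qquad\operatorname{div}B=0,$$
$$\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u-B\otimes B)+\nabla\big(p+\tfrac12|B|^2\big)=0,\qquad p=\rho^\gamma/\gamma,$$
with background state $(\rho,u,B)=(1,0,\bar B)$. Put $m=\rho u$, $b=B-\bar B$ and $V=(\rho-1,m,b)$. Using $\operatorname{div}B=0$, we see that classical solutions satisfy (1.2) with
$$F_j=\Big(m_j,\ \ u_jm-B_jb+\big(p-\bar p+\bar B\cdot b+\tfrac12|b|^2\big)e_j,\ \ u_jB-B_ju\Big),$$
$$\eta=\frac{\rho|u|^2}2+\frac{G(\rho)}{\gamma-1}+\frac{|b|^2}2,\qquad q=\Big(\frac{|u|^2}2+\frac{\rho^{\gamma-1}-1}{\gamma-1}\Big)m+(B\cdot b)u-(u\cdot b)B .$$
The linear part of $F_j$ is
$$A_jV=\big(m_j,\ (\rho-1+\bar B\cdot b)e_j-\bar B_jb,\ m_j\bar B-\bar B_jm\big).$$
This matrix is symmetric, and $\frac12A_jV\cdot V$ is the quadratic part of $q_j$. So (1.3) holds.

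Take $\omega\perp\bar B$. The eigenvalues of $A(\omega)$ are $0$ and the simple pair $\pm c$, where $c^2=1+|\bar B|^2$. An eigenvector for $c$ is $\tilde r=(1,c\omega,\bar B)$. Along the line $V=y\tilde r$ we have
$$F_\omega=\Big(cy,\ \Big[\frac{c^2y^2}{1+y}+\frac{(1+y)^\gamma-1}{\gamma}+|\bar B|^2\Big(y+\frac{y^2}2\Big)\Big]\omega,\ cy\bar B\Big).$$
It follows that
$$\tilde r\cdot D^2F_\omega(0)(\tilde r,\tilde r)=c\,\big(2c^2+\gamma-1+|\bar B|^2\big)>0,$$
so (GN) holds. In particular, both parts of Theorem 1.5 apply to the data $(\rho,u,B)=(1+\varepsilon f,0,\bar B)$, for every nonzero, nonnegative $f\in\mathcal C_0^\infty(\mathbb R^3)$.

## 7. Concluding remarks and open problems

The restriction $n\le3$ enters only through the divergence of $\int^\infty t^{-(n-1)/2}dt$ in Lemma 4.1, and it cannot be removed. For $n\ge4$, small irrotational isentropic data give global solutions by Klainerman's theorem [27], whatever the sign of $M$.

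For data of size $\varepsilon$ with $M$ positive and of order $\varepsilon$, Theorem 1.2 (iii) gives the bounds $C\varepsilon^{-2}$ for $n=2$ and $\exp(C/\varepsilon)$ for $n=3$. These have the same order as the lower bounds for irrotational flows in [23, 24]. We do not know whether the bounds of Corollary 1.3 are optimal for divergence-free $v$.

When $\gamma=1+2/n$, the vortices of Section 5.3 have $\mathcal E=0$ exactly. By Corollary 1.3, multiplying their velocity by any factor larger than $1$ leads to blow-up in finite time.

Three questions remain open. The first is whether all nonconstant irrotational isentropic data blow up, including those with $\kappa E+M\le0$. The second is the nature of the singularity, on which our argument gives no information. The third is whether the alternative in Theorem 1.5 can be improved to blow-up in finite time. For this it would suffice to show that the solutions in part (a) keep a small amplitude as long as they remain classical.

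## References

[1] S. Alinhac, Temps de vie des solutions régulières des équations d'Euler compressibles axisymétriques en dimension deux. *Invent. Math.* 111 (1993).

[2] S. Alinhac, Blowup of small data solutions for a quasilinear wave equation in two space dimensions. *Ann. of Math.* 149 (1999).

[3] X. An, H. Chen, S. Yin, Low regularity ill-posedness and shock formation for 3D ideal compressible MHD. Preprint (2021).

[4] L. Bernhardt, V. Schlue, D. Yu, John's blow up examples and scattering solutions for semi-linear wave equations. arXiv:2404.12878.

[5] T. Buckmaster, S. Shkoller, V. Vicol, Shock formation and vorticity creation for 3D Euler. *Comm. Pure Appl. Math.* 76 (2023).

[6] D. Christodoulou, *The Formation of Shocks in 3-Dimensional Fluids*. EMS, 2007.

[7] D. Christodoulou, S. Miao, *Compressible Flow and Euler's Equations*. International Press, 2014.

[8] C. M. Dafermos, *Hyperbolic Conservation Laws in Continuum Physics*, 4th ed. Springer, 2016.

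[9] Y. Hu, R. Racke, N. Wang, Formation of singularities for one-dimensional relaxed compressible Navier–Stokes equations. *J. Differential Equations* 327 (2022).

[10] Z. Jin, Y. Zhou, Formation of finite-time singularities for nonlinear hyperbolic systems with small initial disturbances. *J. Math. Phys.* 61 (2020).

[11] F. John, Formation of singularities in one-dimensional nonlinear wave propagation. *Comm. Pure Appl. Math.* 27 (1974).

[12] F. John, Blow-up for quasi-linear wave equations in three space dimensions. *Comm. Pure Appl. Math.* 34 (1981).

[13] A. V. Gavrilov, A steady Euler flow with compact support. *Geom. Funct. Anal.* 29 (2019).

[14] N.-A. Lai, A. Palmieri, H. Takamura, A blow-up result for the semilinear Euler–Poisson–Darboux–Tricomi equation with critical power nonlinearity. Preprint (2024).

[15] N.-A. Lai, N. M. Schiavone, Lifespan estimates for the compressible Euler equations with damping via Orlicz spaces techniques. *J. Evol. Equ.* 23 (2023).

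[16] P. D. Lax, Development of singularities of solutions of nonlinear hyperbolic partial differential equations. *J. Math. Phys.* 5 (1964).

[17] J. Luk, J. Speck, Shock formation in solutions to the 2D compressible Euler equations in the presence of non-zero vorticity. *Invent. Math.* 214 (2018).

[18] F. Merle, P. Raphaël, I. Rodnianski, J. Szeftel, On the implosion of a compressible fluid I, II. *Ann. of Math.* 196 (2022).

[19] M. Munk, R. Prim, On the multiplicity of steady gas flows having the same streamline pattern. *Proc. Nat. Acad. Sci. USA* 33 (1947).

[20] M. A. Rammaha, Formation of singularities in compressible fluids in two-space dimensions. *Proc. Amer. Math. Soc.* 107 (1989).

[21] T. C. Sideris, Formation of singularities in solutions to nonlinear hyperbolic equations. *Arch. Rational Mech. Anal.* 86 (1984).

[22] T. C. Sideris, Formation of singularities in three-dimensional compressible fluids. *Comm. Math. Phys.* 101 (1985).

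[23] T. C. Sideris, The lifespan of smooth solutions to the three-dimensional compressible Euler equations and the incompressible limit. *Indiana Univ. Math. J.* 40 (1991).

[24] T. C. Sideris, Delayed singularity formation in 2D compressible flow. *Amer. J. Math.* 119 (1997).

[25] J. Speck, Shock formation for 2D quasilinear wave systems featuring multiple speeds: blowup for the fastest wave, with non-trivial interactions up to the singularity. *Ann. PDE* 4 (2018).

[26] B. T. Yordanov, Q. S. Zhang, Finite time blow up for critical wave equations in high dimensions. *J. Funct. Anal.* 231 (2006).

[27] S. Klainerman, Uniform decay estimates and the Lorentz invariance of the classical wave equation. *Comm. Pure Appl. Math.* 38 (1985).
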